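\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\hp}{\mathrm{h}_{\mathrm{pol}}}
\newcommand{\ep}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\title{Connecting orbits and the local rigidity of flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Using strict subsolutions and minimizing characteristics to construct connecting orbits, we show that the geodesic flow of a Finsler metric near a flat one on $\T^n$ either is smoothly conjugate to a flat flow, or has conjugate points and polynomial entropy at least $n$. Hence, in every dimension, flat Riemannian metrics are strict local minimizers of polynomial entropy, and the Finsler version of Hopf's conjecture holds near flat metrics. For an arbitrary Finsler torus without conjugate points, we obtain smooth action-angle coordinates on an open dense set.
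\end{abstract}

\section{Introduction}

Let $n\geq2$ and $\T^n=\R^n/\Z^n$. A Finsler metric $F$ on $\T^n$ is assumed strongly convex and $C^\infty$ off the zero section, but not necessarily reversible. It is flat if it is translation invariant in suitable coordinates. With $F^*$ the dual norm,
\begin{itemize}
\item $H_F=\frac12(F^*)^2$ is the Hamiltonian of the geodesic flow on $T^*\T^n\setminus0$,
\item $\Sigma_F=\{F^*=1\}$ is the unit cotangent bundle.
\end{itemize}

\subsection{Tori without conjugate points}
A Riemannian torus without conjugate points is flat. This is due to Hopf \cite{Ho} for $n=2$ and to Burago and Ivanov \cite{BI} in general. The statement fails for Finsler metrics, where the expected substitute for flatness is the following

\begin{definition}
$F$ is \textbf{conjugate to a flat metric} if there is a fiberwise homogeneous $C^\infty$ symplectomorphism $\Phi$ of $T^*\T^n\setminus0$ such that $F^*\circ\Phi$ is the dual norm of a flat metric.
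\end{definition}

If $F$ has no conjugate points, then $\Sigma_F$ carries a continuous foliation by invariant Lipschitz graphs, called the Heber foliation \cite{He,CK}. The next problem is recorded as open in \cite{Ch,BC}.

\begin{question}\label{q1}
Let $F$ have no conjugate points. Is its Heber foliation smooth, and is $F$ conjugate to a flat metric?
\end{question}

The closest result we know in arbitrary dimension is that of Arcostanzo, Arnaud, Bolle and Zavidovique \cite{AABZ}, for Tonelli Hamiltonians. They prove that the periodic leaves are accumulated by KAM tori and that a generic leaf is strictly ergodic. This does not give smoothness on any open set.

\subsection{Polynomial entropy}
For a flow $\varphi^t$ on a compact metric space $X$, let $G_X(\ep,T)$ be the least number of sets of diameter less than $\ep$, for the distance $\max_{0\leq t\leq T}d(\varphi^tz,\varphi^tz')$, that cover $X$. The polynomial entropy \cite{Ma} is
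\[
\hp(X)=\lim_{\ep\to0}\limsup_{T\to\infty}\frac{\log G_X(\ep,T)}{\log T}.
\]
We put $\hp(F)=\hp(\Sigma_F)$. Flat metrics have $\hp=n-1$, the minimum among Riemannian metrics on $\T^n$ (see \cite{BL}). For $n=2$, Labrousse \cite{La} showed that they are strict local minimizers within a class of Bott integrable metrics. Bernard and Labrousse \cite{BL} then showed that they are the only minimizers on $\T^2$. These works leave

\begin{question}\label{q2}
Are flat metrics strict minimizers of polynomial entropy on $\T^n$ for $n\geq3$, at least locally?
\end{question}

\subsection{Connecting orbits}
Our approach to Question \ref{q2} is in the spirit of the mechanism by which Jin, Yan and Zhao \cite{JYZ} construct semi-infinite orbits of contact Hamiltonian systems. There, a one-parameter family of strict subsolutions controls the Hamilton-Jacobi equation for large times, and minimizing characteristics turn this control into orbits. No information on the dynamics near the limit set is required. This matters here, because our perturbations are arbitrary and may have no hyperbolic invariant set.

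We work at a resonance. Our family of strict subsolutions exists only on a thin slab of $\T^n$. Gluing it to a global subsolution forces minimizing characteristics to spend a bounded time in the slab, so their departures and returns can be counted. If no resonance is strong enough for this construction, a Newton iteration converges to smooth action-angle coordinates.

\subsection{Main results}
Finsler metrics are compared in $C^r$ on the Euclidean unit tangent bundle.

\begin{theorem}\label{main1}
There is $r=r(n)$ such that every flat Finsler metric $F_0$ on $\T^n$ has a $C^r$-neighborhood in which each Finsler metric $F$ satisfies exactly one of the following:
\begin{enumerate}[(1)]
\item $F$ is conjugate to a flat metric, has no conjugate points, and $\hp(F)=n-1$;
\item $F$ has a non-recurrent geodesic, two homotopic closed geodesics of different lengths, conjugate points, and $\hp(F)\geq n$.
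\end{enumerate}
\end{theorem}

By \cite{BI}, a Riemannian metric in case (1) is flat. This gives

\begin{corollary}\label{cor}
For every $n\geq2$, a non-flat Riemannian metric on $\T^n$ which is sufficiently $C^r$-close to a given flat one has polynomial entropy at least $n$.
\end{corollary}

The second theorem has no smallness assumption.

\begin{theorem}\label{main2}
Let $F$ be any Finsler metric on $\T^n$ without conjugate points. There is an open dense invariant subset of $T^*\T^n\setminus0$, containing all closed orbits, which is covered by $C^\infty$ action-angle charts whose tori are multiples of Heber leaves. In particular, the Heber foliation is $C^\infty$ on an open dense subset of $\Sigma_F$.
\end{theorem}

\begin{remark}
The local forms of Questions \ref{q1} and \ref{q2} are thus settled in every dimension. The global forms are not settled here: far from flat metrics we prove only Theorem \ref{main2}.
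\end{remark}

\subsection{Organization of the paper}
Section 2 collects the variational tools. Section 3 constructs closed and connecting orbits at a strong resonance. Section 4 shows that such resonances are the only obstruction to integrability. Section 5 contains the proofs of the main theorems and an example.

\section{Subsolutions and minimizing characteristics}

We write $\|\cdot\|_j$ for the $C^j$ norm and $(\theta,I)$ for points of $\T^n\times\R^n$. Curves are lifted to $\R^n$ without change of notation. In Sections 2 and 3, $H=h(I)+Q(\theta,I)$ is smooth on $\T^n\times\R^n$, with $\|Q\|_2\leq e\leq1/(2\kappa)$ and
\begin{itemize}
\item[\textbf{(H)}] $\kappa^{-1}\mathrm{Id}\leq D^2h\leq\kappa\,\mathrm{Id}$ on $\R^n$.
\end{itemize}
The frequency map $\omega=\nabla h$ is then a bi-Lipschitz diffeomorphism of $\R^n$. In these two sections, $C$ and the constants in $O(\cdot)$ depend only on $n$ and $\kappa$.

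\subsection{The action function}
Let $L$ and $h^*$ be the Legendre transforms of $H$ and $h$. Then $|L-h^*|\leq e$. Since $Q$ is $e$-Lipschitz in $I$, the definition of $L$ also gives
\begin{equation}\label{leg}
0\leq L(\theta,\zeta)-I\cdot\zeta+H(\theta,I),\qquad
L(\theta,\omega(I))-I\cdot\omega(I)+H(\theta,I)\leq Ce^2.
\end{equation}
Let $A_t(x,y)$ be the least action $\int_0^tL$ of a curve in $\R^n$ from $x$ to $y$. It is attained by the projection of an orbit of $H$, which we call a \textbf{minimizing characteristic}. We recall from weak KAM theory:

\begin{proposition}[see \cite{Fa}]\label{wk}
There is a convex function $\alpha$ on $\R^n$ with $|\alpha-h|\leq e$, Mather's $\alpha$-function, such that for each $c$ there is a Lipschitz $u:\R^n\to\R$ with $u-c\cdot\theta$ periodic and $H(\theta,du)\leq\alpha(c)$ a.e.
\end{proposition}

Let $\beta$ be the Legendre transform of $\alpha$. The next estimate is due to Burago \cite{Bu} for periodic metrics and to Tran and Yu \cite{TY} in the present form.

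\begin{proposition}\label{bur}
For every $M>0$ there is $D_M$, depending on $H$, such that
\[
|A_t(x,y)-t\beta((y-x)/t)|\leq D_M\quad\text{whenever }t\geq1,\ |y-x|\leq Mt.
\]
\end{proposition}

\subsection{Two properties of minimizers}

\begin{lemma}\label{sojourn}
Let $m\in\Z^n$, $t\geq1$, $|m|\leq Mt$ and $c\in\partial\beta(m/t)$. Let $u$ be Lipschitz with $u(x+m)-u(x)=c\cdot m$. Suppose that $H(\theta,du)\leq\alpha(c)-\eta\mathbf 1_S$ a.e., where $S$ is open and $\eta>0$. Then a minimizer of $A_t(x,x+m)$ spends time at most $D_M/\eta$ in $S$.
\end{lemma}

\begin{proof}
Mollify $u$, integrate the first inequality of \eqref{leg} along the minimizer, and pass to the limit using the convexity of $H$ and Fatou's lemma. If $\tau$ is the time spent in $S$, we get $c\cdot m+\eta\tau\leq A_t(x,x+m)+t\alpha(c)$. Since $c\cdot m-t\alpha(c)=t\beta(m/t)$, Proposition \ref{bur} concludes.
\end{proof}

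\begin{lemma}\label{confine}
If $t\geq e^{-1/2}$, a minimizing characteristic for $A_t(x,y)$ satisfies $|\omega(I)-(y-x)/t|\leq C\sqrt e$ at all times.
\end{lemma}

\begin{proof}
Divide $[0,t]$ into intervals of equal length $\tau\in[e^{-1/2},2e^{-1/2}]$. Let $\zeta_1,\zeta_2$ be the mean velocities on two of them, and let $l\in\Z^n$ be nearest to $\tau(\zeta_2-\zeta_1)/2$. Replace the two pieces by segments with velocities $\zeta_1+l/\tau$ and $\zeta_2-l/\tau$, and translate the part between them by $l$. Minimality and Jensen's inequality give
\[
h^*(\zeta_1)+h^*(\zeta_2)\leq h^*(\zeta_1+l/\tau)+h^*(\zeta_2-l/\tau)+4e
\leq2h^*\Big(\frac{\zeta_1+\zeta_2}2\Big)+Ce.
\]
Hence $|\zeta_1-\zeta_2|\leq C\sqrt e$, so all mean velocities are within $C\sqrt e$ of $(y-x)/t$. On each interval $I$ varies by at most $e\tau\leq2\sqrt e$, and $\dot\theta=\omega(I)+O(e)$.
\end{proof}

\section{Orbits created by a strong resonance}

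Put $A=100n^2$, and let $Q_k(I)$, $k\in\Z^n$, be the Fourier coefficients of $Q(\cdot,I)$.

\begin{definition}\label{strong}
Let $h$ satisfy \textbf{(H)} and put $e=N^{-A}$. We say that $h+Q$ has a \textbf{strong resonance of order $N$} at $I_*$ if $\|Q\|_{2n+3}\leq e$ and there is $k\in\Z^n$ with
\[
0<|k|\leq N,\qquad k\cdot\omega(I_*)=0,\qquad|Q_k(I_*)|\geq eN^{-n-3}.
\]
Its resonant zone is $Z=\T^n\times\{|I-I_*|<1/N\}$.
\end{definition}

In this section we fix such a resonance, with $N\geq N_0(n,\kappa)$ large. The exponent $A$ is chosen so that each positive power of $e$ below dominates the powers of $N$ it is compared with. Note that
\begin{equation}\label{coef}
|Q_k(I)|\geq\tfrac12eN^{-n-3}\quad\text{if }|I-I_*|\leq CN^{-n-4}.
\end{equation}

\subsection{Construction of closed orbits}
The following argument goes back to Poincar\'e and Birkhoff.

\begin{proposition}\label{closed}
$Z$ contains two closed orbits with the same period and homology class but different actions.
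\end{proposition}

\begin{proof}
Let $T=N^{n+5}$. The lattice $\Z^n\cap k^\perp$ contains $n-1$ independent vectors of length at most $|k|$. So it contains a point $m$ with $|m/T-\omega(I_*)|\leq CN^{-n-4}$. Let $J=\omega^{-1}(m/T)$.

Since $eT^2$ is small, the variational equation gives $\partial\theta(T)/\partial I(0)=\int_0^TD^2h(I(t))\,dt+O(eT^3)$. Thus $I(0)\mapsto\theta(T)$ is a strongly monotone diffeomorphism. Hence there is a unique orbit from $x$ to $x+m$ in time $T$, and it depends smoothly on $x$. Along it, $I=J+O(eT)$ and $\theta(t)=x+tm/T+O(eT^2)$.

Apply the first inequality of \eqref{leg} to this orbit and the second to the straight segment, both with $I=J$. We obtain
\[
a(x):=A_T(x,x+m)=J\cdot m-Th(J)-\int_0^TQ(x+tm/T,J)\,dt+O(e^2T^3).
\]
The $k$-th Fourier coefficient of $a$ is $-TQ_k(J)+O(e^2T^3)$, which is nonzero by \eqref{coef}. So $\max a>\min a$. Since $da(x)=I(T)-I(0)$, the orbits at a maximum and at a minimum of $a$ are closed.
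\end{proof}

\subsection{Construction of connecting orbits}
Minimizing orbits near a simple resonance are well understood when the averaged potential has a nondegenerate maximum, see for instance \cite{BKZ}. No such assumption is available here.

\begin{theorem}\label{connect}
There are $x_0\in\T^n$, an open neighborhood $S$ of $x_0$, a vector $\omega_1\in k^\perp$ and $D>0$ with the following property. Let $t\geq e^{-1/2}$ and
\begin{equation}\label{adm}
m\in\Z^n\cap k^\perp,\qquad|m/t-\omega_1|\leq\sqrt e.
\end{equation}
Then every minimizing characteristic for $A_t(x_0,x_0+m)$ stays in $\{|I-I_*|\leq1/(2N)\}$ and spends time at most $D$ over $S$.

Moreover, there is a semi-infinite orbit in $Z$ which starts over $x_0$ and whose omega-limit set lies over $\T^n\setminus S$.
\end{theorem}

\begin{proof}
Put $\gamma=N^{-n-6}$. For $l\in\Z^n\setminus\R k$, the projection of $l$ on $k^\perp$ has length at least $1/N$. So the strips $\{\nu\in k^\perp:|l\cdot\nu|<\gamma|l|^{-n-1}\}$ have total width at most $C\gamma N$. We can therefore choose $\omega_1\in k^\perp$ with $|\omega_1-\omega(I_*)|\leq N^{-n-4}$ and
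\begin{equation}\label{dio}
|l\cdot\omega_1|\geq\gamma|l|^{-n-1}\quad\text{for all }l\in\Z^n\setminus\R k.
\end{equation}
The assertion on $I$ now follows from Lemma \ref{confine}.

Let $I_1=\omega^{-1}(\omega_1)$, and let $R(\theta)$ be the sum of the Fourier modes of $Q(\cdot,I_1)$ with index in $\R k$. By \eqref{dio} there is a smooth periodic $v$ with
\begin{equation}\label{cohom}
\omega_1\cdot dv=R-Q(\cdot,I_1),\qquad\|v\|_1\leq Ce/\gamma.
\end{equation}
Let $x_0$ be a minimum point of $R$, and set
\[
s(\theta)=\frac{k\cdot(\theta-x_0)}{|k|},\quad\eta=\frac{eN^{-n-3}}8,\quad\lambda=N^{-n-4},\quad p_0=\sqrt{\eta/\kappa}.
\]
The function $R$ depends only on $s$, is $Ce$-Lipschitz, and has oscillation at least $4\eta$ by \eqref{coef}. Hence $R\leq\max R-3\eta$ on the slab $\{|s|\leq\lambda\}$. In particular, distinct integer translates of this slab are disjoint. Put $S=\{|s|<\lambda/2\}+\Z^n$.

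Given $t$ and $m$, choose $c\in\partial\beta(m/t)$ and let $u$ be as in Proposition \ref{wk}. As $|\alpha-h|\leq e$, we have $|\omega(c)-m/t|\leq C\sqrt e$. Let $c_0$ be the minimum point of $h$ on the line $c+\R k$. Then $\omega(c_0)\in k^\perp$, and both $c$ and $c_0$ are within $C\sqrt e$ of $I_1$. Consider the one-parameter family
\[
V_p(\theta)=c_0\cdot\theta+v(\theta)+p\,s(\theta),\qquad|p|\leq p_0.
\]

\medskip
\textbf{Claim 1:} $H(\theta,dV_p)\leq\alpha(c)-\eta$ on $\{|s|\leq\lambda\}$.

\medskip
\textit{Proof of the claim}: Taylor's formula, the choice of $c_0$ and \eqref{cohom} give
\[
H(\theta,dV_p)\leq h(c_0)+\eta/2+R(\theta)+Ce^{3/2}/\gamma.
\]
To bound $\alpha(c)$ from below, take a straight line with velocity $\omega(c_0)$ on which $R=\max R$. Since $u$ is a subsolution, the long-time average of $L+\alpha(c)$ on this line is at least $c\cdot\omega(c_0)=c_0\cdot\omega(c_0)$. Also $Q(\cdot,c_0)=R-\omega(c_0)\cdot dv+O(e^{3/2}/\gamma)$, and $\omega(c_0)\cdot dv$ averages to zero on the line. By \eqref{leg},
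\[
\alpha(c)\geq h(c_0)+\max R-Ce^{3/2}/\gamma.
\]
As $e^{3/2}/\gamma=o(\eta)$ when $N\to\infty$, the claim follows.

\medskip
\textbf{Claim 2:} On each hyperplane $\{s=\mathrm{const}\}$, the oscillation of $w:=u-V_0$ is at most $p_0\lambda/4$.

\medskip
\textit{Proof of the claim}: Let $x,y$ lie in such a hyperplane, and put $\mu=e^{1/(8n+8)}$, $\tau_0=\mu/\sqrt e$. Take a bump function $\psi\geq0$ on $\T^n$, supported in the $\mu$-ball about $y$ and equal to $1$ on the $\mu/2$-ball, with $\|\psi\|_{2n+2}\leq C\mu^{-2n-2}$. The sum at $x$ of its modes with index in $\R k$ is its mean over the subtorus $x+k^\perp$, whose volume is at most $N$. So \eqref{dio} gives
\[
\frac1{\tau_0}\int_{\tau_0}^{2\tau_0}\psi(x+\tau\omega_1)\,d\tau\geq\frac{\mu^{n-1}}{CN}-\frac{C\mu^{-2n-2}}{\gamma\tau_0}>0.
\]
Hence $|y+l-x-\tau\omega_1|\leq\mu$ for some $\tau\in[\tau_0,2\tau_0]$ and $l\in\Z^n$. Since $\mu|k|<1$, we have $l\in k^\perp$, and so $w(y+l)=w(y)$.

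Let $\zeta=(y+l-x)/\tau\in k^\perp$. Then $L(\theta,\zeta)-c\cdot\zeta+\alpha(c)\leq C|\zeta-\omega(c)|^2+2e$. We integrate along the segment from $x$ to $y+l$, use $c\cdot\zeta=c_0\cdot\zeta$, and find
\[
w(y)-w(x)\leq C\tau(\mu^2/\tau^2+e)+2\|v\|_0\leq C\mu\sqrt e\leq p_0\lambda/4.
\]
This proves the claim.

\medskip
We now glue $u$ to the family $V_p$. Let $w_\pm$ be the minimum of $w$ on $\{s=\pm\lambda\}$, and let $\sigma=p_0\max\{|s|-\lambda/2,0\}$. On the half slab $\{0\leq\pm s\leq\lambda\}$ put
\[
\hat w=\max\{-\sigma,\min\{\sigma,w-w_\pm\}\}.
\]
Then $\hat w$ vanishes for $|s|\leq\lambda/2$, and by Claim 2 it equals $w-w_\pm$ near $\{s=\pm\lambda\}$. Replace $dw$ by $d\hat w$ on the slab and, periodically, on its translates. The result is a bounded closed form on $\R^n$. It has a Lipschitz primitive $\tilde w$, which is invariant under $\Z^n\cap k^\perp$ because $w$ is.

The function $\tilde u=V_0+\tilde w$ satisfies $\tilde u(x_0+m)-\tilde u(x_0)=c\cdot m$. Outside the slabs, $d\tilde u=du$. Inside them, $d\tilde u$ is a.e. one of $du$, $dV_0$, $dV_{\pm p_0}$, and on $S$ it is $dV_0$. By Claim 1,
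\[
H(\theta,d\tilde u)\leq\alpha(c)-\eta\mathbf1_S\quad\text{a.e.}
\]
Lemma \ref{sojourn} gives the time bound, with $D=D_M/\eta$ and $M=|\omega_1|+1$.

Finally, vectors $m$ satisfying \eqref{adm} exist for all large $t$. As $t\to\infty$, a subsequence of the characteristics converges to a semi-infinite orbit in $Z$ which spends time at most $D$ over $S$. Its speed is bounded, so it has no omega-limit point over $S$.
\end{proof}

\subsection{Counting the characteristics}
As in \cite{Ma,BL}, orbits will be distinguished by the times of their transitions.

\begin{proposition}\label{count}
Let $X$ be a compact invariant set of a smooth flow on a manifold. Suppose that an open subset of the manifold, contained in $X$, is identified with $Z$ by a diffeomorphism carrying the vector field to that of $H$. Then $\hp(X)\geq n+1$.
\end{proposition}

\begin{proof}
Let $T$ be a large integer. Consider triples $(a,b,m)$, where $a\in[0,T]$ and $b\in[2T,3T]$ are integers and $m$ satisfies \eqref{adm} with $t=b-a$. There are at least $\delta T^{n+1}$ triples, with $\delta>0$ independent of $T$. To each we assign a point of $X$ whose orbit follows, during $[a,b]$, a characteristic from Theorem \ref{connect}.

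Choose $\rho\in(0,1/4)$ such that the $2\rho$-ball about $x_0$ lies in $S$. Choose $\ep>0$ so that a point of $X$ within $\ep$ of a point of $\{|I-I_*|\leq1/(2N)\}$ lies in $Z$, with $\theta$-distance less than $\rho$ from it.

Consider a family of triples whose orbits remain pairwise $\ep$-close during $[0,3T]$, and take a member with the least $a$. At the starting time $a'$ of any other member, its projection is within $\rho$ of $x_0$. Its speed is bounded, so it spends a definite time over $S$ during $[a',a'+1]$. By Theorem \ref{connect}, the number of values of $a'$ is bounded independently of $T$. The same holds for the final times, by considering the greatest $b$. Two members with the same $(a,b)$ project to $\rho$-close loops, so they have the same $m$.

The family therefore has bounded cardinality, and $G_X(\ep,3T)\geq\delta'T^{n+1}$ with $\delta'>0$ independent of $T$.
\end{proof}

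\section{A criterion for smooth integrability}

Put $a=2n+3$ and $[h]_j=\max_{2\leq i\leq j}\sup|D^ih|$. We denote by $\bar f(I)$ the mean of $f(\cdot,I)$. We use the standard estimates for products, compositions, inverses and interpolation in $C^j$ norms \cite{Ha}. We also use mollifiers $S_N$ at scale $1/N$ on $\T^n\times\R^n$, which satisfy
\[
\|S_Nf\|_{j+i}\leq C_{i,j}N^i\|f\|_j,\qquad\|f-S_Nf\|_0\leq C_jN^{-j}\|f\|_j.
\]

\subsection{The linearized equation}
Once the values on the resonances are removed, the linearized equation has no small divisors. This observation appears in the work of Roy \cite{Ro} on deformations of integrable systems. We need it with estimates.

\begin{lemma}\label{linear}
Assume \textbf{(H)} and $[h]_a\leq\kappa$. For $f\in C^\infty(\T^n\times\R^n)$ with all $\|f\|_j$ finite, there are smooth $K,R$ such that
\[
\omega\cdot\partial_\theta K=f-\bar f-R,\qquad\|R\|_0\leq\sum_{k\neq0}\ \sup_{k\cdot\omega(I)=0}|f_k(I)|,
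\]
\[
\|K\|_j+\|R\|_j\leq C(n,\kappa,j)\big(\|f\|_{j+a}+\|f\|_a[h]_{j+a}\big)\quad\text{for all }j\geq0.
\]
\end{lemma}

\begin{proof}
Write $g(\theta,\nu)=f(\theta,\omega^{-1}(\nu))$, and let $\pi_k$ be the orthogonal projection onto $k^\perp$. For $k\neq0$,
\[
g_k(\nu)=g_k(\pi_k\nu)+(k\cdot\nu)\,b_k(\nu),\qquad
b_k(\nu)=\int_0^1\frac{k\cdot\nabla g_k}{|k|^2}\big(\pi_k\nu+t(\nu-\pi_k\nu)\big)\,dt.
\]
Let $R$ and $K$ have mean zero and Fourier coefficients $g_k\circ\pi_k$ and $b_k/(2\pi\sqrt{-1})$. Since $|k|^l\|g_k\|_i\leq C\|g\|_{i+l}$, their $C^j$ norms in the variables $(\theta,\nu)$ are at most $C\|g\|_{j+n+2}$. Each of the changes of variables $I\mapsto\nu$ and $\nu\mapsto I$ turns a function $\phi$ into one whose $C^j$ norm is at most $C(\|\phi\|_j+\|\phi\|_1[h]_{j+1})$. As $a\geq n+4$, the estimate follows.
\end{proof}

\subsection{The iteration}

\begin{theorem}\label{alt}
Let $h$ satisfy \textbf{(H)}, with all $[h]_j$ finite. Let $B$ be a closed ball, $2B$ its concentric double, and $\sigma>0$. There are $r=r(n)$ and $\ep_0>0$ such that, for every smooth $H=h+P$ on $\T^n\times2B$ with $\|P\|_r\leq\ep_0$, one of the following holds:
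\begin{enumerate}[(a)]
\item there is an exact symplectic $C^\infty$ embedding $\Phi:\T^n\times B\to\T^n\times2B$, which is $\sigma$-close to the inclusion in $C^1$, with $H\circ\Phi=h_\infty(I)$ and $D^2h_\infty>0$;
\item there are a Hamiltonian $h'+Q$ with a strong resonance to which Section 3 applies, and a symplectic embedding $\Psi$ of its resonant zone into $\T^n\times2B$, with $H\circ\Psi=h'+Q$.
\end{enumerate}
The number $\ep_0$ does not change when a linear function is added to $h$.
\end{theorem}

\begin{proof}
Take $r=4(a+2)(a+3)(A+1)$ and define
\[
N_i=\ep_i^{-1/(A+1)},\qquad\ep_{i+1}=\ep_i/N_i.
\]
Let $B_i=(1+2^{-i})B$. Choose cutoffs $\chi_i(I),\chi_i'(I)$ with values in $[0,1]$, with $C^j$ norms at most $C_j^{i+1}$, and such that
\begin{itemize}
\item $\chi_i=1$ on $B_{i+1}$ and $\operatorname{supp}\chi_i\subset(1+\frac582^{-i})B$,
\item $\chi_i'=1$ on $(1+\frac342^{-i})B$ and $\operatorname{supp}\chi_i'\subset\operatorname{int}B_i$.
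\end{itemize}
All constants below depend on $h$ only through $D^2h$, which gives the last assertion. For fixed $C$, we have $C^{i+1}\leq N_i^{1/4}$ for all $i$ once $\ep_0$ is small.

We construct $H_i=h_i+P_i$ on $\T^n\times B_i$, starting from $h_0=h$, $P_0=P$. With $M_i(j)=1+[h]_{j+a+1}+\sum_{l\leq i}\|P_l\|_j$, the induction hypothesis is
\begin{equation}\label{ind}
\|P_i\|_0\leq\ep_i,\qquad M_i(r)\leq\ep_i^{-a-2}.
\end{equation}
Set $f^i=S_{N_i}(\chi_iP_i)$ and $h_{i+1}=h_i+\bar f^i$. By interpolation, $\|P_i\|_{a+2}\leq C\ep_iN_i^{1/4}$. Therefore
\begin{equation}\label{low}
\|f^i\|_{a+2}+\|\chi_i'P_i\|_{a+2}\leq\ep_iN_i^{1/2}.
\end{equation}
In particular, after enlarging $\kappa$ once, all $h_i$ satisfy the assumptions of Lemma \ref{linear}. In describing one step we write $\ep,N,f$ for $\ep_i,N_i,f^i$.

Suppose that $|(P_i)_k(I_*)|>\ep N^{-n-2}$ for some $I_*\in\operatorname{supp}\chi_i$ and some $0<|k|\leq N$ with $k\cdot\nabla h_i(I_*)=0$. Since $\ep N=N^{-A}$, \eqref{low} shows that $h_i+\chi_i'P_i$ has a strong resonance of order $N$ at $I_*$. Its resonant zone lies in $\{\chi_i'=1\}$. We stop, and (b) holds with $\Psi$ the composition of the preceding changes of variables.

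Otherwise, apply Lemma \ref{linear} to $h_i$ and $f$. By the choice of $r$,
\[
N^n\|f-\chi_iP_i\|_0+\sum_{|k|>N}\|f_k\|_0\leq C^{i+1}N^{n-r}\ep^{-a-2}\leq\ep^2.
\]
It follows that $\|R\|_0\leq C\ep N^{-2}$. By \eqref{low}, both $K$ and $g:=f-\bar f-R$ have $C^2$ norm at most $\ep N$. The Hamiltonian flow $\phi^t_i$ of $K$ therefore maps $\T^n\times B_{i+1}$ into $\T^n\times B_i$ for $t\in[0,1]$. As $\frac d{dt}h_i\circ\phi_i^t=-g\circ\phi_i^t$, we have $H_i\circ\phi_i^1=h_{i+1}+P_{i+1}$, where
\[
P_{i+1}=R+(P_i-f)+(P_i\circ\phi_i^1-P_i)-\int_0^1(g\circ\phi_i^t-g)\,dt.
\]
Thus $\|P_{i+1}\|_0\leq C\ep N^{-2}+C\ep^2N^2\leq\ep_{i+1}$.

For the higher norms, note that $h_i-h$ is a sum of functions mollified with parameters at most $N$. Hence
\[
\|f\|_{j+a+1}+[h_i]_{j+a+1}\leq C_j^{i+1}N^{a+1}M_i(j).
\]
The composition estimates give $\|P_{i+1}\|_j\leq C_j(\|P_i\|_j+\|f\|_j+\|R\|_j+\|K\|_{j+1})$. By Lemma \ref{linear}, for every $j$,
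\begin{equation}\label{high}
M_{i+1}(j)\leq C_j^{i+1}N_i^{a+1}M_i(j).
\end{equation}
With $j=r$, this proves \eqref{ind} for $i+1$.

Assume that the construction never stops. For each $j$ we have $C_j^{i+1}\leq N_i$ for large $i$. So \eqref{high} gives $\sup_i\ep_i^{a+2}M_i(j)<\infty$ for every $j$. Interpolating with $\|P_i\|_0\leq\ep_i$, we get $\sup_i\ep_i^{-1/2}\|P_i\|_j<\infty$ for every $j$. Hence $\sum_i\|f^i\|_j$ and $\sum_i\|\phi_i^1-\mathrm{id}\|_j$ converge for every $j$. Thus $h_i$ and $\phi_0^1\circ\dots\circ\phi_i^1$ converge in $C^\infty$ on $B$ and $\T^n\times B$. The limits satisfy (a), because $\sum\ep_iN_i\to0$ as $\ep_0\to0$.
\end{proof}

\section{Applications to Finsler tori}

Let $d$ be the distance of $F$ on $\R^n$, let $\|z\|=\lim_{t\to\infty}d(0,tz)/t$ be the stable norm, and let $\|\cdot\|_*$ be its dual. If $F$ has no conjugate points, then by the Cartan-Hadamard theorem all geodesics minimize in $\R^n$ and $d$ is smooth off the diagonal. A closed geodesic of class $m$ then has length $\|m\|$. So $H_F$ has the property
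\begin{itemize}
\item[\textbf{(A)}] closed orbits with the same period and homology class have the same action $\oint(p\,dq-H\,dt)$.
\end{itemize}
This property is inherited under pullback by a symplectic embedding and under constant rescalings of momenta and time. By Proposition \ref{closed}, it excludes case (b) of Theorem \ref{alt}.

\subsection{Metrics near a flat one}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $h$ be a smooth function satisfying \textbf{(H)} and equal to $H_{F_0}$ on $\{F_0^*\geq1/2\}$. One obtains it as a regularized maximum of $H_{F_0}$ and $\delta(1+|I|^2)$ with $\delta$ small. Cover $\{F_0^*=1\}\subset\R^n$ by the interiors of finitely many balls $B$ with $2B\subset\{3/4<F_0^*<3/2\}$. If $F$ is close to $F_0$, Theorem \ref{alt} applies to $H_F$ on each ball, with $\sigma$ small. (We increase $r$ by one to pass from $F$ to $F^*$.)

\medskip
Suppose that (b) holds for some ball. A closed orbit of period $T$ and length $\ell$ has action $\ell^2/(2T)$. So Proposition \ref{closed} gives two homotopic closed geodesics of different lengths, and $F$ has conjugate points. Theorem \ref{connect} gives a non-recurrent orbit.

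Proposition \ref{count} gives $\hp(X)\geq n+1$ for $X=\{1/2\leq F^*\leq2\}$. The flow satisfies $\varphi^t(\lambda z)=\lambda\varphi^{\lambda t}(z)$. Dividing the range of $\lambda$ into $O(T)$ intervals, we find for each $\ep$ constants $\ep',C>0$ with $G_X(\ep,T)\leq CT\,G_{\Sigma_F}(\ep',2T)$. Hence $\hp(F)\geq n$, and (2) holds.

\medskip
Suppose that (a) holds for every ball. For $c\in B$, the torus $\Phi(\T^n\times\{c\})$ is the graph of a closed form $\xi_c$, whose class is $c$ because $\Phi$ is exact. These forms are smooth in $(x,c)$, and $\partial_c\xi$ is close to the identity. The flow on the graph is conjugate to the linear flow with frequency $\nabla h_\infty(c)$, so it is minimal for a dense set of $c$.

Two smooth closed forms of the same class agree at some point. Therefore, for a dense set of $c$, $\xi_c$ is the only smooth closed form of class $c$ with invariant graph. By continuity in $c$, the families from different balls agree on overlaps of their interiors, and $\xi_{\lambda c}=\lambda\xi_c$ whenever both sides are defined. They extend to a homogeneous family indexed by $c\in\R^n\setminus0$.

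For each $x$, the map $c\mapsto\xi_c(x)$ is a proper local diffeomorphism of $\R^n\setminus0$ of degree one, hence a diffeomorphism. Put $U(x,c)=\int_0^x\xi_c$. For each $c$, the map $x\mapsto\partial_cU$ induces a local diffeomorphism of $\T^n$ homotopic to the identity, hence a diffeomorphism. Thus $U$ generates a homogeneous symplectomorphism $(\partial_cU,c)\mapsto(x,\xi_c(x))$. It pulls $H_F$ back to a $2$-homogeneous function of $c$ with positive definite Hessian.

So $F$ is conjugate to a flat metric, and $\hp(F)=n-1$. Every orbit lies on a smooth invariant Lagrangian graph, so there are no conjugate points, and (1) holds.
\end{proof}

\subsection{Arbitrary metrics without conjugate points}
Let $F$ have no conjugate points. Call $u$ a $c$-subsolution if $u-c\cdot x$ is periodic and $u(y)-u(x)\leq d(x,y)$ for all $x,y$. A geodesic is calibrated by $u$ if equality holds along it. The following description of the Heber foliation is known \cite{He,CK}. For completeness we prove it in the non-reversible case, following \cite{AABZ}.

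\begin{lemma}\label{heber}
For $\|c\|_*=1$ there is a $c$-subsolution, unique up to constants. It is $C^1$, and its differential $\xi_c$ has invariant graph. The map $(x,c)\mapsto\xi_c(x)$ is a homeomorphism onto $\Sigma_F$. If $c\cdot m=\|m\|$ for some $m\in\Z^n\setminus0$, then $\xi_c$ is smooth and all orbits on its graph have period $\|m\|$. These periodic leaves are dense and contain all closed orbits of $\Sigma_F$.
\end{lemma}

\begin{proof}
At a critical point of $x\mapsto d(x,x+m)$, the segment from $x$ to $x+m$ closes up smoothly, so the critical value is $\|m\|$. The function is therefore constant. Thus every $x$ lies on a closed geodesic of class $m$, which depends smoothly on $x$.

Let $\|c\|_*=1$. The formula $u(x)=\inf_m(d(m,x)+c\cdot m)$ defines a $c$-subsolution. Choose $z\neq0$ with $c\cdot z=\|z\|$, and lattice points $m_j\to\infty$ whose distance to $\R_+z$ tends to zero. Then $\|m_j\|-c\cdot m_j\to0$. So the closed geodesics of class $m_j$ through $x$ subconverge to a complete unit speed geodesic $g$, with $g(0)=x$, which is calibrated by every $c$-subsolution $u$. The smooth bounds
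\[
u(g(1))-d(\cdot,g(1))\leq u\leq u(g(-1))+d(g(-1),\cdot)
\]
touch at $x$. Hence $du(x)$ exists and is the covector dual to $\dot g(0)$. The same holds at each point of any complete calibrated geodesic. This gives uniqueness and invariance. Continuity in $(x,c)$ follows because calibration passes to limits.

Suppose $\|c\|_*=\|c'\|_*=\|(c+c')/2\|_*=1$, with subsolutions $u,u'$. Every point lies on a geodesic calibrated by $(u+u')/2$, and hence by both $u$ and $u'$. So $du=du'$ and $c=c'$. The dual ball is thus strictly convex.

If $\xi_c(x)=\xi_{c'}(x)$, then $(u+u')/2$ calibrates a complete geodesic. This forces $\|(c+c')/2\|_*=1$, so $c=c'$. Hence $c\mapsto\xi_c(x)$ is a continuous injection between $(n-1)$-spheres, and so a homeomorphism.

If $c\cdot m=\|m\|$, the closed geodesics of class $m$ are calibrated, so they fill the graph of $\xi_c$. By strict convexity, the supporting covector $c$ depends continuously on the direction $z$. Rational directions therefore give a dense set of $c$.
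\end{proof}

The use of the Burago-Ivanov theorem at a periodic leaf in the next proof is an idea of \cite{AABZ}.

\begin{proof}[Proof of Theorem \ref{main2}]
By Lemma \ref{heber} and homogeneity, it suffices to construct a chart around the graph of a periodic leaf $\xi$, of period $T$. For small $\delta>0$ consider
\[
H_\delta(x,I)=\delta^{-2}\big(H_F(x,\xi(x)+\delta I)-\tfrac12\big)=\delta^{-1}y+G+O(\delta).
\]
Here $y=Y(x)\cdot I$, the vector field $Y$ has a $T$-periodic flow, and $G$ is a positive definite quadratic form in $I$. Error terms are meant in every $C^j$ norm on compact sets.

The Hamiltonian flow $\varphi_y^t$ is the cotangent lift of the flow of $Y$. Put
\[
\bar G=\frac1T\int_0^TG\circ\varphi_y^t\,dt,\qquad W=\frac1T\int_0^Tt\,(G-\bar G)\circ\varphi_y^t\,dt.
\]
The derivative of $W$ along $\varphi^t_y$ is $G-\bar G$. So the time-$\delta$ map $\psi_\delta$ of the Hamiltonian $W$ satisfies
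\begin{equation}\label{nf}
H_\delta\circ\psi_\delta=\delta^{-1}y+\bar G+O(\delta).
\end{equation}

\textbf{Claim:} The Riemannian metric with Hamiltonian $\bar G$ is flat.

\medskip
\textit{Proof of the claim}: The maps $\varphi_y^t$ form a compact group preserving $\bar G$. By \eqref{nf}, $\varphi_y^{-t/\delta}\circ\varphi_{H_\delta}^t$ converges to $\varphi_{\bar G}^t$ in $C^1$ on compact sets, uniformly for bounded $t$. Since $F$ has no conjugate points and $\varphi_y^t$ maps fibers to fibers, the images of a vertical subspace under these maps are transverse to the vertical for all $t>0$. A conjugate point of $\bar G$ would give a path of Lagrangian subspaces with transverse endpoints and nonzero Maslov index, because all crossings have the same sign. This persists under uniform approximation, which is a contradiction. The claim now follows from \cite{BI}.

\medskip
The field $Y$ is a Killing field of this flat metric, so it is parallel. After a diffeomorphism of $\T^n$, both $y$ and $\bar G$ depend only on $I$. We apply Theorem \ref{alt} to \eqref{nf}, with $h=\delta^{-1}y+\bar G$ and $B$ the unit ball. This is allowed for small $\delta$, because $\ep_0$ does not depend on the linear term. Property \textbf{(A)} excludes (b).

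Hence (a) holds. For $\sigma$ and $\delta$ small, it gives a smooth action-angle chart whose image contains the graph of $\xi$, and whose tori are graphs of closed forms. After scaling to $\Sigma_F$, each of these forms is the differential of a subsolution that calibrates complete geodesics. By Lemma \ref{heber}, it is a Heber leaf.
\end{proof}

\subsection{The size of the gap}

\begin{example}
Consider $dx^2+b(x)\,dy^2$ on $\T^2$, where $b$ is a Morse function close to $1$. Its flow is Bott integrable with nondegenerate critical circles, so $\hp\leq2$ by \cite{Ma}. For $n\geq3$, take its product with a flat $\T^{n-2}$. A unit covector of the product is described by a unit covector of each factor and by the ratio of the speeds. Hence $\hp\leq2+(n-3)+1=n$. These metrics are not flat, so the bound in Corollary \ref{cor} is attained.
\end{example}

In view of Theorem \ref{main2}, the smoothness asked for in Question \ref{q1} can fail only on a closed nowhere dense set of non-periodic leaves. Our argument does not reach these leaves, since the iteration needs a smooth invariant torus to start from. We end with

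\begin{question}
Let $n\geq3$ and let $F$ have no conjugate points. Is every Heber leaf smooth, with a flow smoothly conjugate to a linear one?
\end{question}

\end{document}
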